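\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\EW}{\overline{\mathbb{E}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Dimension-free stochastic homogenization]{Dimension-Free Stochastic Homogenization at High Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $d\geq 3$ stochastic homogenization of the conductivity equation takes place at the optimal rate, with a constant that is independent of the dimension and is an explicit power of the contrast. For every stationary, possibly anisotropic, measurable conductivity with unit range of dependence and eigenvalues in $[1,\Lambda]$, $\Lambda\geq2$, the variance of the corrector is at most $c\Lambda^7\log^{10}\Lambda$, where $c$ is an absolute constant. Consequently, the homogenization error at scale $\ep$ is at most $c\,\ep\Lambda^4\log^5\Lambda$, and the projected mean-square displacement of the associated diffusion at time $t$ yields the effective conductivity up to an error $c\,t^{-1}\Lambda^7\log^{10}\Lambda$. For media built from independent cells the corrector bound improves to $c\Lambda^{1+5/(d-2)}$, whereas no bound can grow more slowly than $\Lambda$.
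\end{abstract}

\maketitle

\section{Introduction}
On large scales, a random conductivity $\kappa$ in the equation
\begin{equation*}
\nabla\cdot(\kappa\nabla u)=0\quad\text{in }\R^d
\end{equation*}
may be replaced by a constant matrix $\kappa^*$, the \emph{effective conductivity}. To use this fact, for instance to model a heterogeneous background in electrical impedance tomography, one has to know how large the scale must be, and one has to compute $\kappa^*$. Both tasks become harder as the contrast $\Lambda$ of the medium and the dimension $d$ increase.

Piiroinen and Simon \cite{PS} propose to compute $\kappa^*$ from the mean-square displacement of the diffusion $X$ generated by $\nabla\cdot\kappa\nabla$. Their motivation is the difficulty of high contrast media, and the advantage they put forward is a convergence rate that does not depend on the dimension. For $d=2,3$ and media satisfying a spectral gap inequality, they show that the bias at time $t$ is at most $C/t$, up to logarithms if $d=2$. This is the continuum counterpart of results in \cite{GM,Egloffe}, and it rests on the argument of Kipnis and Varadhan \cite{KV} and the estimates of Gloria and Otto \cite{GO17}. However, $C$ is an unspecified function of $d$ and $\Lambda$. Such a bound does not exclude that the diffusion has to be run for a time which is exponentially large in either parameter.

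In this work we remove both obstacles. For every $d\geq3$, every stationary conductivity with unit range of dependence and $I\leq\kappa\leq\Lambda I$, $\Lambda\geq 2$, and every unit vector $\xi$, we prove that the corrector $\eta^\xi$ satisfies
\begin{equation}\label{eqn:intro1}
\M\int_{[0,1)^d}(\eta^\xi)^2\dd x\leq c\Lambda^7\log^{10}\Lambda
\end{equation}
with an \emph{absolute} constant $c$. It follows that for all $t>0$
\begin{equation*}
0\leq\frac{\EW(\xi\cdot(X_t-X_0))^2}{2t}-\xi\cdot\kappa^*\xi\leq\frac{c\Lambda^7\log^{10}\Lambda}{t},
\end{equation*}
and that the root mean square error of homogenization at scale $\ep$ is at most $c\,\ep\Lambda^4\log^5\Lambda$. If the medium consists of independent cells, as a random checkerboard does, the right-hand side of (\ref{eqn:intro1}) can be replaced by $c\Lambda^{1+5/(d-2)}$. A laminate shows that it can never be replaced by less than $\Lambda/768$. We thus determine the worst possible size of the corrector up to absolute constants when $d\geq\log\Lambda$ and the cells are independent. We do the same for general media when $d\geq\Lambda^3$.

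Quantitative stochastic homogenization goes back to Yurinskii \cite{Yu}. Following Naddaf and Spencer \cite{NS}, Gloria and Otto \cite{GO11,GO17} obtained optimal corrector bounds from concentration inequalities. A finite range of dependence does not provide such inequalities. For this class of media an algebraic rate is due to Armstrong and Smart \cite{AS}, and optimal rates are due to Armstrong, Kuusi and Mourrat, cf.~\cite{AKM}, and to Gloria and Otto \cite{GO15}. In all of these works $d$ and $\Lambda$ are fixed. The dependence on the contrast was taken up by Armstrong and Kuusi \cite{AK}, who proved that homogenization sets in by the scale $\exp(C\log^2\Lambda)$. Very recently, Armstrong, Kuusi and Loher \cite{AKL} reduced this scale to a power of $\Lambda$, with an exponent and a prefactor that are allowed to depend on $d$. The renormalization theory of \cite{AK,AKL} reaches further than ours in several respects: it covers the plane and more general coefficients, and it gives quenched regularity estimates. What is new in (\ref{eqn:intro1}) is that the optimal rate comes with an explicit power of the contrast, and that neither this power nor the prefactor depends on the dimension. We are not aware of any earlier rate for this class of media which is uniform in $d$, even at fixed large contrast.

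Our proof does not use renormalization or large-scale regularity. It has three parts. For independent cells we follow the strategy of \cite{GO11}, which combines a concentration inequality with a Caccioppoli inequality in probability. We apply it to spatial averages of the corrector and use Hardy's inequality in place of Green function estimates. This makes all constants explicit, and it makes factors of the form $c^d$ harmless, because only their $d$-th roots enter the final bound. Next, we cut a medium of finite range into independent blocks by inserting deterministic corridors, and we recover the original medium by polynomial extrapolation. The tool for this is the argument by which Nisan and Szegedy \cite{NiS} bounded the approximate degree of the OR function; the smooth dependence on a dilution parameter studied by Duerinckx and Gloria \cite{DG} is a related idea. These two steps give a bound that is polynomial in $d$ and $\Lambda$. Finally, for $d\geq\Lambda^3$ we use an uncertainty principle: a centered field with bounded range of dependence has almost no spectrum at frequencies below a small multiple of $\sqrt d$.

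The paper is organized as follows. Section \ref{sec:not} fixes the notation, and Section \ref{sec:media} describes the media and the auxiliary problem. The three parts of the argument occupy Sections \ref{sec:iid}, \ref{sec:range} and \ref{sec:high}. In Section \ref{sec:main} we state and prove the main results, and Section \ref{sec:concl} lists what remains open.

\section{Notation}\label{sec:not}
Throughout, $d\geq3$, $\Lambda\geq2$ and
\begin{equation*}
\beta:=\frac{2}{d-2},\qquad\text{so that}\quad d\beta=2+2\beta .
\end{equation*}
We set $Q:=[0,1)^d$ and $Q_z:=z+Q$ for $z\in\Z^d$. The Euclidean and the maximum norm are $\lvert\cdot\rvert$ and $\lvert\cdot\rvert_\infty$, and $\lvert v\rvert_\kappa^2:=v\cdot\kappa v$. By $g_r$ we denote the centered Gaussian density on $\R^d$ with covariance $r^2I$; convolution with $g_r$ is the Fourier multiplier $e^{-r^2\lvert k\rvert^2/2}$. The bracket $[S]$ equals $1$ if the statement $S$ holds and $0$ otherwise.

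The medium is defined on a probability space $(\Gamma,\mathcal G,\mathcal P)$ with expectation $\M$. The symbol $\EW$ stands for the expectation over the medium together with any further randomness, such as a diffusion path.

The letter $c$, with or without a subscript, denotes a positive \emph{absolute} constant. It never depends on $d$, on $\Lambda$ or on the law of the medium, and without a subscript it may change from line to line. Fixed powers of $d$ are absorbed into $c^d$ without comment.

\section{Random media and the auxiliary problem}\label{sec:media}
\subsection{Assumptions}
The conductivity $\kappa$ is a measurable random field of symmetric $d\times d$ matrices whose law is invariant under translations by $\Z^d$. We always assume (A1) and (A2) below, and we say so when we use (A3).
\begin{enumerate}
\item[(A1)] $I\leq\kappa(x)\leq\Lambda I$ for a.e.\ $x$, almost surely.
\item[(A2)] The restrictions of $\kappa$ to two Borel sets are independent whenever these sets are at distance at least $1$ in the maximum norm.
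\item[(A3)] The restrictions $\kappa(z+\cdot)\vert_Q$, $z\in\Z^d$, are independent and identically distributed.
\end{enumerate}
Clearly (A3) implies (A2). Under (A3) the conductivity inside a cell is arbitrary; in particular, periodic media are included. Any other finite range of dependence, as for Poisson inclusions of bounded size, reduces to (A2) by scaling.

\subsection{Stationary fields}
For a $\Z^d$-stationary scalar or vector field $F$ we write
\begin{equation*}
\lVert F\rVert_p:=\Big(\M\int_Q\lvert F\rvert^p\dd x\Big)^{1/p},\qquad\lVert F\rVert:=\lVert F\rVert_2,
\end{equation*}
and $\HH$ is the Hilbert space of such fields with $\lVert F\rVert<\infty$. The translations by $y\in\R^d$ form a strongly continuous unitary group on $\HH$. Hence every $F\in\HH$ has a \emph{spectral measure} $\nu_F$, defined by
\begin{equation*}
\left<F,F(\cdot+y)\right>=\int_{\R^d}e^{ik\cdot y}\dd\nu_F(k),
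\end{equation*}
and Fourier multipliers $m(D)$, $D=-i\nabla$, are defined by the spectral theorem. By (A2) the medium is ergodic, so $[D=0]F$ is the constant $\M\int_QF\dd x$.

Applied pointwise in $x$, the expectation $\M$ is the orthogonal projection onto the deterministic periodic fields. It commutes with all multipliers, and $\nu_{\M F}$ is carried by $2\pi\Z^d$. We shall use two more orthogonal projections,
\begin{equation*}
\PP:=[D\neq0]\,\frac{D\otimes D}{\lvert D\rvert^2},\qquad\Pi_\rho:=[\lvert D\rvert\leq\rho]\,(1-\M),\quad\rho>0 .
\end{equation*}
The range of $\PP$ consists of the gradient fields with mean zero. The projection $\Pi_\rho$ extracts the random fluctuations at frequencies up to $\rho$.

\subsection{The auxiliary problem}
For $\xi\in\R^d$ there is a unique $\chi^\xi$ in the range of $\PP$ such that
\begin{equation}\label{eqn:aux}
\PP\kappa(\xi+\chi^\xi)=0,
\end{equation}
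cf.~\cite{JKO}. The electric field and the current are $E^\xi:=\xi+\chi^\xi$ and $J^\xi:=\kappa E^\xi$, and the effective conductivity is given by $\kappa^*\xi:=\M\int_QJ^\xi\dd x$. Unless stated otherwise, $\xi$ is a unit vector, and we drop it from the notation. We have
\begin{equation*}
\lVert\chi\rVert^2\leq\lVert E\rVert^2\leq\left<E,\kappa E\right>=\xi\cdot\kappa^*\xi\leq\Lambda,\qquad\lVert J\rVert\leq\Lambda .
\end{equation*}
Therefore the normalized pair
\begin{equation*}
Y:=(\Lambda^{-1/2}E,\ \Lambda^{-1}J)
\end{equation*}
satisfies $\lVert Y\rVert^2\leq2$. The quantity we have to estimate is the length
\begin{equation}\label{eqn:H}
H:=\sup_{\lvert\xi\rvert=1}\Big(\int_{k\neq0}\lvert k\rvert^{-2}\dd\nu_Y(k)\Big)^{1/2}.
\end{equation}
If $H$ is finite, then $\eta:=\Delta^{-1}\nabla\cdot\chi$ is a stationary field with mean zero and $\nabla\eta=\chi$. It is called the \emph{corrector}, and
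\begin{equation}\label{eqn:etaH}
\lVert\eta\rVert^2\leq\Lambda H^2,\qquad\big\lVert\lvert D\rvert^{-1}(J-\kappa^*\xi)\big\rVert\leq\Lambda H .
\end{equation}
The integral in (\ref{eqn:H}) equals $\int_0^\infty2s\,\nu_Y\{0<\lvert k\rvert<1/s\}\dd s$, and $\M Y$ has no spectrum in $\{0<\lvert k\rvert<1\}$. Thus, for every $L\geq1$,
\begin{equation}\label{eqn:layer}
H^2\leq2L^2+\sup_{\lvert\xi\rvert=1}\int_L^\infty2s\,\lVert\Pi_{1/s}Y\rVert^2\dd s .
\end{equation}
The next three sections provide bounds for $\lVert\Pi_\rho Y\rVert$.

\section{Media with independent cells}\label{sec:iid}
In this section we prove the following estimate.

\begin{proposition}\label{prop:iid}
Assume \textup{(A3)}. Then for all $\rho>0$
\begin{equation*}
\lVert\Pi_\rho Y\rVert^2\leq\log^5\Big(\Lambda+\frac{\Lambda}{\rho}\Big)\Big(\frac{c\Lambda^\beta\rho}{\sqrt d}\Big)^d .
\end{equation*}
\end{proposition}

We regularize (\ref{eqn:aux}) by a zero order term. For $\mu\in(0,1]$ and every coefficient field satisfying (A1), the equation
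\begin{equation}\label{eqn:mass}
\mu\eta_\mu-\nabla\cdot\kappa(\xi+\nabla\eta_\mu)=0\quad\text{in }\R^d
\end{equation}
has a unique solution with uniformly bounded local $H^1$ norms, cf.~\cite{GO17}. It is stationary, and by De Giorgi's theorem it is bounded in terms of $d$, $\Lambda$ and $\mu$. We use this last fact only to know that all moments are finite. Define $E_\mu$, $J_\mu$ and $Y_\mu$ as above with $\nabla\eta_\mu$ in place of $\chi$, and let
\begin{equation*}
W_z:=\int_{Q_z}\lvert E_\mu\rvert_\kappa^2\dd x
\end{equation*}
be the energy in the cell $Q_z$. Equation (\ref{eqn:mass}) may be tested in $\HH$ with stationary fields. The test functions $1$ and $\eta_\mu$ show that $\eta_\mu$ has mean zero and that $\lVert\nabla\eta_\mu\rVert^2\leq\Lambda$.

\begin{lemma}\label{lem:cacc}
Let $q$ be an odd positive integer and $M:=\lVert\eta_\mu\rVert_{2q}$. Then
\begin{equation}\label{eqn:energy}
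(\M W_z^q)^{1/q}\leq c^d\Lambda(1+M)^2,
\end{equation}
and for every $r>0$
\begin{equation}\label{eqn:dicho}
M\leq\max\big\{6rq\sqrt\Lambda,\ 4\lVert\eta_\mu*g_r\rVert_{2q}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi:=(1-\operatorname{dist}(\cdot,Q))_+$. Testing (\ref{eqn:mass}) with $\phi^2\eta_\mu$ gives
\begin{equation*}
\int\phi^2\lvert E_\mu\rvert^2_\kappa\dd x\leq\int(\phi\xi-2\eta_\mu\nabla\phi)\cdot\kappa\,\phi E_\mu\dd x .
\end{equation*}
Hence $W_0\leq8\Lambda\int_{[-1,2]^d}(1+\eta_\mu^2)\dd x$, and (\ref{eqn:energy}) follows by stationarity and the inequalities of Minkowski and Jensen.

Next we test with $\eta_\mu^{2q-1}$, as in \cite{GO11}. This gives
$\M\int_Q\eta_\mu^{2q-2}\,\nabla\eta_\mu\cdot\kappa(\xi+\nabla\eta_\mu)\dd x\leq0$. By the Cauchy-Schwarz inequality, the field $\psi:=\eta_\mu^q$ therefore satisfies
\begin{equation*}
\lVert\psi\rVert^2=M^{2q},\qquad\lVert\nabla\psi\rVert^2\leq q^2\Lambda M^{2q-2}.
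\end{equation*}
Consider its local mean $a:=\psi*g_r$ and its local standard deviation $s:=(\psi^2*g_r-a^2)^{1/2}$. If $M>6rq\sqrt\Lambda$, then
\begin{equation*}
\lVert s\rVert^2=\lVert\psi\rVert^2-\lVert a\rVert^2=\int(1-e^{-r^2\lvert k\rvert^2})\dd\nu_\psi\leq r^2\lVert\nabla\psi\rVert^2\leq\frac{M^{2q}}{36},
\end{equation*}
and consequently
\begin{equation}\label{eqn:good}
\M\int_Q[\lvert a\rvert>4s]\,a^2\dd x\geq\lVert a\rVert^2-16\lVert s\rVert^2\geq\frac12M^{2q}.
\end{equation}
Since $q$ is odd, $\lvert y^{1/q}-1\rvert\leq2\lvert y-1\rvert$ for all $y\in\R$. Fix a point $x$ with $\lvert a(x)\rvert>4s(x)$, apply this inequality to $y=\psi(x')/a(x)$, and integrate against $g_r(x-x')\dd x'$. We obtain
\begin{equation*}
\Big\lvert\frac{\eta_\mu*g_r(x)}{a(x)^{1/q}}-1\Big\rvert\leq\frac{2s(x)}{\lvert a(x)\rvert}<\frac12 .
\end{equation*}
Together with (\ref{eqn:good}) this yields $\lVert\eta_\mu*g_r\rVert_{2q}\geq M/4$.
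\end{proof}

We now tie the parameters together. Let $h_0\geq3$ be an absolute constant, to be fixed below. Given $h\geq\max\{h_0,\log d,\log\Lambda\}$, we set
\begin{equation}\label{eqn:param}
\mu:=e^{-20h},\qquad\gamma:=e^{-11h},\qquad q:=\text{the least odd integer}\geq12dh,
\end{equation}
and again $M:=\lVert\eta_\mu\rVert_{2q}$. Then
\begin{equation}\label{eqn:param2}
\gamma^2\Lambda\leq\mu/16,\qquad\gamma\sqrt d\leq1,\qquad(1+\sqrt d/\gamma)^{d/q}\leq e .
\end{equation}

We need the moment version of the Efron-Stein inequality \cite[Theorem 2]{BBLM}. Let $Z$ be a bounded function of independent random elements, and let $Z'_z$ be obtained from $Z$ by replacing the $z$-th element with an independent copy. Then, for $q\geq1$,
\begin{equation}\label{eqn:ES}
\big(\M(Z-\M Z)^{2q}\big)^{1/q}\leq cq\,\Big(\EW\Big\{\sum_z(Z-Z_z')^2\Big\}^q\Big)^{1/q}.
\end{equation}
The inequality extends from finitely to countably many elements by martingale convergence and Jensen's inequality.

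\begin{lemma}\label{lem:sens}
Assume \textup{(A3)} and \eqref{eqn:param}. There is a constant $c_1\geq1$ such that for $1\leq r\leq1/\gamma$
\begin{align}
\lVert(1-\M)\eta_\mu*g_r\rVert_{2q}^2&\leq c_1^d\,q\,\Lambda^2r^{2-d}(1+M)^2,\label{eqn:sens1}\\
\lVert(1-\M)Y_\mu*g_r\rVert^2&\leq c_1^d\,q\,\Lambda\,r^{-d}(1+M)^2.\label{eqn:sens2}
\end{align}
\end{lemma}

\begin{proof}
Fix $x_0\in Q$ and write $g:=g_r(\cdot-x_0)$. Up to additive constants, the values at $x_0$ of $\eta_\mu*g_r$ and of the $i$-th components of $E_\mu*g_r$ and $J_\mu*g_r$ are of the form
\begin{equation*}
Z=\int_{\R^d}(f\eta_\mu+G\cdot J_\mu)\dd x,
\end{equation*}
where $(f,G)$ is $(g,0)$, $(-\partial_ig,0)$ and $(0,ge_i)$, respectively. Let $v\in H^1(\R^d)$ solve the adjoint problem
\begin{equation}\label{eqn:adj}
\int(\mu vw+\nabla v\cdot\kappa\nabla w)\dd x=\int(fw+G\cdot\kappa\nabla w)\dd x\quad\text{for all }w\in H^1(\R^d),
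\end{equation}
and put $V:=G-\nabla v$.

We first derive a deterministic bound for $V$. Let $\varpi(x):=e^{\gamma\lvert x-x_0\rvert}$ and
\begin{equation*}
N^2:=\int\varpi^2(\mu v^2+\lvert\nabla v\rvert_\kappa^2)\dd x .
\end{equation*}
Truncating $\varpi$ at a level which is afterwards sent to infinity, we may take $w=\varpi^2v$ in (\ref{eqn:adj}). This gives
\begin{equation*}
N^2=-2\int v\nabla\varpi\cdot\kappa\,\varpi\nabla v\dd x+\int\varpi f\,\varpi v\dd x+\int\varpi G\cdot\kappa(\varpi\nabla v+2v\nabla\varpi)\dd x .
\end{equation*}
By (\ref{eqn:param2}) we have $\lvert v\nabla\varpi\rvert_\kappa\leq\frac14\sqrt\mu\,\varpi\lvert v\rvert$. So the first term is at most $N^2/4$, the third is at most $2\sqrt\Lambda\,\lVert\varpi G\rVert_{L^2}N$, and $\lVert\nabla(\varpi v)\rVert_{L^2}\leq2N$. For the second term we use Hardy's inequality,
\begin{equation*}
\Big\lVert\frac{\varpi v}{\lvert x-x_0\rvert}\Big\rVert_{L^2}\leq\frac{2}{d-2}\lVert\nabla(\varpi v)\rVert_{L^2}\leq4N .
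\end{equation*}
Altogether,
\begin{equation}\label{eqn:V}
\int\varpi^2\lvert V\rvert_\kappa^2\dd x\leq cK,\qquad K:=\int\varpi^2\big(\lvert x-x_0\rvert^2f^2+\Lambda\lvert G\rvert^2\big)\dd x .
\end{equation}
Since $\gamma r\leq1$ and
\begin{equation*}
\int(1+\lvert x\rvert^4)e^{2\lvert x\rvert}g_1^2\dd x\leq c\int e^{\lvert x\rvert^2/2}g_1^2\dd x=c\,(2\pi)^{-d/2}\leq c,
\end{equation*}
scaling shows that $K$ is at most $cr^{2-d}$, $cr^{-d}$ and $c\Lambda r^{-d}$ in the three cases.

Now resample the cell $Q_z$, and mark all quantities belonging to the new medium with a prime. The difference $w:=\eta_\mu'-\eta_\mu$ is the $H^1(\R^d)$ solution of
\begin{equation*}
\mu w-\nabla\cdot\kappa\nabla w=\nabla\cdot(\kappa'-\kappa)E_\mu' .
\end{equation*}
Moreover, $J'_\mu-J_\mu=\kappa\nabla w+(\kappa'-\kappa)E'_\mu$. Testing the equation for $w$ with $v$ and using (\ref{eqn:adj}), we find
\begin{equation*}
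Z_z'-Z=\int_{Q_z}V\cdot(\kappa'-\kappa)E_\mu'\dd x .
\end{equation*}
As $\kappa\leq\Lambda\kappa'$ and $\kappa'\leq\Lambda\kappa$, it follows that
\begin{equation*}
(Z_z'-Z)^2\leq4\Lambda\,W_z'\int_{Q_z}\lvert V\rvert_\kappa^2\dd x,
\end{equation*}
where $W_z'$ has the same law as $W_0$. On $Q_z$ we have $\varpi\geq e^{\gamma\lvert z\rvert-1}$, so (\ref{eqn:V}) gives
\begin{equation*}
\sum_z(Z'_z-Z)^2\leq c\Lambda K\,\sup_ze^{-2\gamma\lvert z\rvert}W_z' .
\end{equation*}
We bound the $q$-th power of the supremum by a sum. From $\lvert z\rvert\geq d^{-1/2}\sum_i\lvert z_i\rvert$ we get
\begin{equation*}
\EW\sup_z\big(e^{-2\gamma\lvert z\rvert}W_z'\big)^q\leq\M W_0^q\sum_ze^{-2\gamma\lvert z\rvert}\leq(1+\sqrt d/\gamma)^d\,\M W_0^q .
\end{equation*}
By (\ref{eqn:ES}), (\ref{eqn:param2}) and (\ref{eqn:energy}),
\begin{equation*}
\big(\M(Z-\M Z)^{2q}\big)^{1/q}\leq c^d\,q\,\Lambda^2K(1+M)^2,
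\end{equation*}
uniformly in $x_0$. It remains to insert the three bounds for $K$, to sum over the components and to recall the normalization of $Y_\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:iid}]
We first show that, with the parameters (\ref{eqn:param}),
\begin{equation}\label{eqn:M}
(1+M)^2\leq c^dh^4\Lambda^{1+2\beta}.
\end{equation}
Choose $r:=(64c_1^dq\Lambda^2)^{1/(d-2)}$. Then $1\leq r\leq cq\Lambda^\beta\leq ce^{4h}$, and we fix $h_0$ so large that this implies $r\leq1/\gamma$. By (\ref{eqn:sens1}),
\begin{equation*}
\lVert(1-\M)\eta_\mu*g_r\rVert_{2q}\leq(1+M)/8 .
\end{equation*}
The periodic function $\M\eta_\mu$ has mean zero, so $\lVert\M\eta_\mu\rVert\leq\sqrt\Lambda$ by the Poincar\'e inequality on the torus. Expanding it in a Fourier series, we see that
\begin{equation*}
\sup\,\lvert\M\eta_\mu*g_r\rvert\leq\sqrt\Lambda\,\Big(\sum_{n\in\Z^d}e^{-4\pi^2\lvert n\rvert^2}\Big)^{1/2}\leq2^d\sqrt\Lambda .
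\end{equation*}
Now (\ref{eqn:dicho}) shows that $M\leq6rq\sqrt\Lambda$ or $M\leq2^{d+3}\sqrt\Lambda+1$. Either alternative gives (\ref{eqn:M}).

Next we remove the regularization. For $\mu'<\mu$, subtracting the two equations (\ref{eqn:mass}) and testing with $\eta_\mu-\eta_{\mu'}$ gives
\begin{equation*}
\lVert E_\mu-E_{\mu'}\rVert^2\leq-\left<\mu\eta_\mu-\mu'\eta_{\mu'},\eta_\mu-\eta_{\mu'}\right>\leq2\mu\lVert\eta_\mu\rVert\,\lVert\eta_{\mu'}\rVert .
\end{equation*}
We apply this along the sequence $\mu_j:=e^{-20(h+j)}$, $j\geq0$, and use (\ref{eqn:M}) with $h+j$ in place of $h$. The gradients $\nabla\eta_{\mu_j}$ form a Cauchy sequence. Since $\mu_j\eta_{\mu_j}\rightarrow0$, their limit solves (\ref{eqn:aux}). Summing the increments, we obtain
\begin{equation}\label{eqn:remove}
\lVert Y-Y_\mu\rVert^2\leq2\lVert E-E_\mu\rVert^2\leq c^dh^4\Lambda^5e^{-20h}\leq c^de^{-h}.
\end{equation}

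For $\rho\geq\sqrt d$ the proposition is trivial, because $\lVert Y\rVert^2\leq2$. For $\rho<\sqrt d$ we now take $r:=\sqrt d/\rho$ and $h:=h_0d\log(d\Lambda r)$, so that $1\leq r\leq1/\gamma$ and $e^{-h}\leq r^{-d}$. We have $e^{-r^2\lvert k\rvert^2}\geq e^{-d}$ for $\lvert k\rvert\leq\rho$. Hence (\ref{eqn:sens2}), (\ref{eqn:M}) and (\ref{eqn:remove}) give
\begin{equation*}
\lVert\Pi_\rho Y\rVert^2\leq e^d\lVert(1-\M)Y*g_r\rVert^2\leq c^dh^5\Lambda^{2+2\beta}r^{-d}.
\end{equation*}
This is the assertion, since $2+2\beta=d\beta$ and $h\leq cd^2\log(\Lambda+\Lambda/\rho)$.
\end{proof}

\section{Media with finite range of dependence}\label{sec:range}
Under (A2) alone a cell cannot be resampled, and (\ref{eqn:ES}) is not available. We shall nevertheless deduce the general case from Proposition \ref{prop:iid}. The following lemma is a vector-valued form of the symmetrization argument in \cite{NiS}.

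\begin{lemma}\label{lem:or}
Let $f$ be a polynomial of degree at most $N\geq1$ on $\{0,1\}^\ell$ with coefficients in a normed space. If $\ell\geq8dN^2\log(4d)$, then
\begin{equation*}
\lVert f(0)\rVert\leq\Big(1+\frac1d\Big)\max_{\sigma\neq0}\lVert f(\sigma)\rVert .
\end{equation*}
\end{lemma}

\begin{proof}
Let $p(\theta)$ be the expectation of $f(\sigma)$ when the coordinates of $\sigma$ are independent and equal $1$ with probability $\theta$. Then $p$ is a polynomial of degree at most $N$, and $p(0)=f(0)$. Put
\begin{equation*}
S:=\max_{[0,1]}\lVert p\rVert,\qquad m:=\max_{\sigma\neq0}\lVert f(\sigma)\rVert,\qquad\theta_0:=\frac1{8dN^2}.
\end{equation*}
For $\theta\geq\theta_0$ the probability of $\sigma=0$ is at most $e^{-\ell\theta_0}\leq1/(4d)$, so that $\lVert p(\theta)\rVert\leq m+S/(4d)$. Markov's inequality for polynomials, applied after composition with linear functionals, gives $\lVert p'\rVert\leq2N^2S$ on $[0,1]$. Thus $\lVert p(\theta)-p(\theta_0)\rVert\leq S/(4d)$ for $\theta\leq\theta_0$. Hence $S\leq m+S/(2d)$, which implies $S\leq(1+1/d)m$.
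\end{proof}

\begin{proposition}\label{prop:range}
For all $0<\rho\leq1$
\begin{equation*}
\lVert\Pi_\rho Y\rVert^2\leq\Big(c\sqrt d\,\Lambda^{1+\beta}\rho\,\log^5\frac{d\Lambda}{\rho}\Big)^d+c\rho^4 .
\end{equation*}
\end{proposition}

\begin{proof}
Set
\begin{equation*}
h:=\log(d\Lambda/\rho),\qquad n:=\lceil h\sqrt\Lambda\,\rceil,\qquad\ell:=\lceil8d(n+1)^2\log(4d)\rceil\leq cd\Lambda h^3 .
\end{equation*}
In this proof we work with $\ell\Z^d$-stationary fields and average their norms over $\ell Q$. The resulting Hilbert space contains $\HH$ isometrically, and $\M$, $\PP$ and $\Pi_\rho$ extend to it. For an $\ell\Z^d$-stationary conductivity $a$ satisfying (A1), we write $\chi(a)$ and $Y(a)$ for the corresponding fields.

First we approximate $Y(a)$ by a polynomial in $a$. Let $T_n$ be the Chebyshev polynomial of degree $n$ and
\begin{equation*}
R(x):=T_n\Big(\frac{\Lambda+1-2x}{\Lambda-1}\Big)\Big/T_n\Big(\frac{\Lambda+1}{\Lambda-1}\Big),\qquad R_1(x):=\frac{1-R(x)}{x}.
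\end{equation*}
Then $R_1$ is a polynomial of degree $n-1$, and $\lvert R\rvert\leq2e^{-2n/\sqrt\Lambda}$ on $[1,\Lambda]$. On the range of $\PP$ the operator $\PP a$ is self-adjoint with spectrum in $[1,\Lambda]$, and $\PP a\chi(a)=-\PP a\xi$. Therefore
\begin{equation*}
\chi_n(a):=-R_1(\PP a)\PP a\xi\quad\text{satisfies}\quad\chi(a)-\chi_n(a)=R(\PP a)\chi(a).
\end{equation*}
Define $Y_n(a)$ like $Y(a)$, with $\chi_n(a)$ in place of $\chi(a)$. It is a polynomial of degree at most $n+1$ in $a$, and
\begin{equation}\label{eqn:poly}
\lVert Y(a)-Y_n(a)\rVert\leq4\sqrt\Lambda\,e^{-2h}\leq\rho^2 .
\end{equation}

Next we insert corridors. For $\sigma=(\sigma^1,\dots,\sigma^d)$ with $\sigma^i\in\{0,1\}^{\Z/\ell\Z}$, let
\begin{equation*}
\kappa^\sigma(x):=I+(\kappa(x)-I)\prod_{i=1}^d\big(1-\sigma^i_{\lfloor x_i\rfloor}\big).
\end{equation*}
This field is $\ell\Z^d$-stationary and satisfies (A1), and $\kappa^0=\kappa$. The map $\sigma\mapsto\Pi_\rho Y_n(\kappa^\sigma)$ is a polynomial of degree at most $n+1$ in each group of variables $\sigma^i$. We apply Lemma \ref{lem:or} to the $d$ groups in turn. Since $(1+1/d)^d\leq e$, we obtain with (\ref{eqn:poly})
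\begin{equation}\label{eqn:transfer}
\lVert\Pi_\rho Y(\kappa)\rVert\leq e\max\big\{\lVert\Pi_\rho Y(\kappa^\sigma)\rVert:\sigma^i\neq0\text{ for all }i\big\}+(1+e)\rho^2 .
\end{equation}

Take any $\sigma$ occurring in this maximum, and choose $y\in\Z^d$ with $\sigma^i_{y_i}=1$ for all $i$. The restriction of $\kappa^\sigma$ to the block $y+\ell Q_z$ depends only on the restriction of $\kappa$ to $y+\ell z+[1,\ell)^d$. Each of the latter sets is at distance at least $1$, in the maximum norm, from the union of all the others. By (A2), the rescaled field $\kappa^\sigma(y+\ell\,\cdot)$ therefore satisfies (A3). Rescaling multiplies frequencies by $\ell$, so Proposition \ref{prop:iid} yields
\begin{equation*}
\lVert\Pi_\rho Y(\kappa^\sigma)\rVert^2\leq h^5\Big(\frac{c\Lambda^\beta\ell\rho}{\sqrt d}\Big)^d\leq\big(c\sqrt d\,\Lambda^{1+\beta}h^5\rho\big)^d .
\end{equation*}
Inserting this into (\ref{eqn:transfer}) completes the proof.
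\end{proof}

\section{High dimensions}\label{sec:high}
Proposition \ref{prop:range} controls frequencies below roughly $d^{-1/2}\Lambda^{-1-\beta}$. We now show that, when $d$ is large compared with $\Lambda$, the frequencies between this threshold and $1$ carry very little mass.

We call $F\in\HH$ \emph{$R$-local} if, for every open set $U$, the restriction $F\vert_U$ is a measurable function of the restriction of $\kappa$ to $U+[-R,R]^d$. Deterministic periodic fields are $0$-local.

\begin{lemma}\label{lem:unc}
If $F$ is $\frac12$-local, then $\lVert\Pi_{\sqrt d/8}F\rVert^2\leq e^{-d}\lVert F\rVert^2$.
\end{lemma}

\begin{proof}
Let $F_0:=(1-\M)F$. The function $y\mapsto\left<F_0,F_0(\cdot+y)\right>$ is bounded by $\lVert F\rVert^2$, and by (A2) it vanishes outside $[-2,2]^d$. Hence $\nu_{F_0}$ has a density bounded by $(2/\pi)^d\lVert F\rVert^2$. A Euclidean ball of radius $\rho$ has volume at most $(2\pi e\rho^2/d)^{d/2}$. For $\rho=\sqrt d/8$ its $\nu_{F_0}$-measure is thus at most $(e/(8\pi))^{d/2}\lVert F\rVert^2\leq e^{-d}\lVert F\rVert^2$.
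\end{proof}

By this lemma, $\PP$ acts on local fields almost like an operator whose range is of order $d^{-1/2}$. It can then be applied many times before locality is lost.

\begin{proposition}\label{prop:high}
There is an absolute constant $d_0$ such that $\lVert\Pi_1Y\rVert\leq cd^{-5}$ whenever $d\geq\max\{d_0,\Lambda^3\}$.
\end{proposition}

\begin{proof}
Let $N:=\lceil3\log d\rceil$, $\alpha:=24/\sqrt d$, $\delta:=2N\alpha$ and
\begin{equation*}
m(k):=\Big(\frac{\sin\alpha\lvert k\rvert}{\alpha\lvert k\rvert}\Big)^{2N}.
\end{equation*}
Then $0\leq m\leq1$, and $m(k)\leq9^{-N}\leq d^{-6}$ for $\lvert k\rvert\geq\sqrt d/8$. The bounded symbol $(1-m(k))\,k\otimes k/\lvert k\rvert^2$ extends to an entire function of exponential type $\delta$. By the Paley-Wiener-Schwartz theorem, $\PP(1-m(D))$ acts on each realization by convolution with a distribution supported in the closed ball of radius $\delta$. Consequently the contraction
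\begin{equation*}
\widetilde\PP:=\PP\M+\PP(1-m(D))(1-\M)
\end{equation*}
maps $R$-local fields to $(R+\delta)$-local fields; note that $\PP\M F$ is deterministic. Moreover, $\PP-\widetilde\PP=\PP m(D)(1-\M)$. For large $d$, Lemma \ref{lem:unc} therefore gives
\begin{equation}\label{eqn:Ptilde}
\lVert(\PP-\widetilde\PP)F\rVert\leq(e^{-d/2}+d^{-6})\lVert F\rVert\leq2d^{-6}\lVert F\rVert\quad\text{for all $\tfrac12$-local }F.
\end{equation}

Put $b:=I-\kappa/\Lambda$, so that $0\leq b\leq(1-1/\Lambda)I$. Equation (\ref{eqn:aux}) is equivalent to $E=\xi+\PP bE$. We define
\begin{equation*}
\widetilde E_0:=\xi,\qquad\widetilde E_{j+1}:=\xi+\widetilde\PP b\widetilde E_j,\qquad n:=\lceil6\Lambda\log d\rceil .
\end{equation*}
By induction, $\lVert\widetilde E_j\rVert\leq\Lambda$ and $\widetilde E_j$ is $j\delta$-local. Since $\Lambda\leq d^{1/3}$, we have
\begin{equation*}
n\delta\leq cd^{-1/6}\log^2d\leq\tfrac12
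\end{equation*}
if $d_0$ is large enough. So (\ref{eqn:Ptilde}) applies for all $j<n$, and
\begin{equation*}
\lVert E-\widetilde E_{j+1}\rVert\leq(1-1/\Lambda)\lVert E-\widetilde E_j\rVert+2d^{-6}\Lambda .
\end{equation*}
It follows that
\begin{equation*}
\lVert E-\widetilde E_n\rVert\leq e^{-n/\Lambda}\sqrt\Lambda+2d^{-6}\Lambda^2\leq3d^{-5}.
\end{equation*}
Thus $Y$ lies within $cd^{-5}$ of the $\frac12$-local field $(\Lambda^{-1/2}\widetilde E_n,\Lambda^{-1}\kappa\widetilde E_n)$. One more application of Lemma \ref{lem:unc}, with $d_0\geq64$, proves the claim.
\end{proof}

\section{Dimension-free stochastic homogenization}\label{sec:main}
\subsection{The corrector}
We can now prove our main result. Recall that $c$ denotes an absolute constant.

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $\Lambda\geq2$, and let $\kappa$ satisfy \textup{(A1)} and \textup{(A2)}. Then the length $H$ from \eqref{eqn:H} and the corrector in any unit direction satisfy
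\begin{equation}\label{eqn:main}
H\leq c\Lambda^3\log^5\Lambda,\qquad\lVert\eta\rVert^2\leq\Lambda H^2\leq c\Lambda^7\log^{10}\Lambda .
\end{equation}
More precisely:
\begin{enumerate}
\item[(i)] $H\leq c\sqrt d\,\Lambda^{d/(d-2)}\log^5(d\Lambda)$.
\item[(ii)] If $d\geq\Lambda^3$, then $H\leq c$, and hence $\lVert\eta\rVert^2\leq c\Lambda$.
\item[(iii)] If \textup{(A3)} holds, then $H^2\leq c\Lambda^{5/(d-2)}$, and hence $\lVert\eta\rVert^2\leq c\Lambda^{1+5/(d-2)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), let $L:=c_2\sqrt d\,\Lambda^{1+\beta}\log^5(d\Lambda)$ with $c_2\geq3$. For $s\geq L$ we have
\begin{equation*}
\log^5(d\Lambda s)\leq\log^5(d\Lambda L)\big(1+\log(s/L)\big)^5\leq c\log^5(c_2)\log^5(d\Lambda)\,(s/L)^{1/6}.
\end{equation*}
If $c_2$ is large enough, Proposition \ref{prop:range} therefore gives
\begin{equation*}
\lVert\Pi_{1/s}Y\rVert^2\leq(L/s)^{5d/6}+cs^{-4}\leq(L/s)^{5/2}+cs^{-4}.
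\end{equation*}
By (\ref{eqn:layer}), $H\leq cL$. This is (i), because $1+\beta=d/(d-2)$.

In (ii) we may assume that $d$ exceeds any given absolute constant, since otherwise both $d$ and $\Lambda$ are bounded and (i) applies. We use (\ref{eqn:layer}) with $L=1$. By Proposition \ref{prop:high}, the interval $1\leq s\leq d^2$ contributes at most $cd^4d^{-10}$. For $s\geq d^2$ and large $d$ we have $\sqrt d\,\Lambda^{1+\beta}\leq d^{9/10}\leq s^{9/20}$ and $d\Lambda\leq s$. Proposition \ref{prop:range} then gives
\begin{equation*}
\lVert\Pi_{1/s}Y\rVert^2\leq\big(cs^{-11/20}\log^5s\big)^d+cs^{-4}\leq s^{-d/2}+cs^{-4}.
\end{equation*}
This proves (ii).

For (iii), Proposition \ref{prop:iid} gives $\lVert\Pi_{1/s}Y\rVert^2\leq(\Lambda s)^{1/10}(c_3\Lambda^\beta/s)^d$ for $s\geq1$, with some $c_3\geq1$. Let $L:=c_3\Lambda^{5\beta/4}$. For $s\geq L$ this bound equals
\begin{equation*}
(\Lambda L)^{1/10}\Lambda^{-d\beta/4}(L/s)^{d-1/10}\leq c\,(L/s)^{5/2},
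\end{equation*}
because $\Lambda L\leq c_3\Lambda^{7/2}$ and $d\beta/4>1/2$. Again $H\leq cL$ by (\ref{eqn:layer}).

Finally, we deduce (\ref{eqn:main}). For $d\leq6$ it follows from (i), since $1+\beta\leq3$. For $7\leq d<\Lambda^3$ it follows from (i) as well, since $\sqrt d\,\Lambda^{1+\beta}\leq\Lambda^{3/2+7/5}\leq\Lambda^3$. For $d\geq\Lambda^3$ it follows from (ii). The bounds on $\eta$ are consequences of (\ref{eqn:etaH}).
\end{proof}

Linear growth in $\Lambda$ cannot be avoided.

\begin{proposition}\label{prop:lower}
For all $d\geq3$ and $\Lambda\geq2$ there is a medium satisfying \textup{(A1)} and \textup{(A3)} for which $\lVert\eta^{e_1}\rVert^2\geq\Lambda/768$.
\end{proposition}

\begin{proof}
Let $s$ be the $1$-periodic function which equals $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$. Consider the deterministic laminate
\begin{equation*}
\kappa:=I+(\Lambda-1)\,v\otimes v,\qquad v(x):=\frac{\sqrt\Lambda\,e_1+s(x_2)e_2}{\sqrt{\Lambda+1}} .
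\end{equation*}
Let $\eta=\eta(x_2)$ be the periodic function with mean zero and
\begin{equation*}
\eta'=-\frac{\kappa_{21}}{\kappa_{22}}=-\frac{\Lambda-1}{2\sqrt\Lambda}\,s .
\end{equation*}
The current $\kappa(e_1+\nabla\eta)$ depends only on $x_2$ and its second component vanishes, so it is divergence-free. Hence $\eta$ is the corrector. It is a sawtooth function with $\lVert\eta\rVert^2=(\Lambda-1)^2/(192\Lambda)\geq\Lambda/768$.
\end{proof}

\begin{remark}
It follows that the supremum of $\lVert\eta\rVert^2$ over all media with independent cells is comparable to $\Lambda$, with absolute constants, as soon as $d\geq\log\Lambda$. The same holds for the supremum over all media of unit range as soon as $d\geq\Lambda^3$.
\end{remark}

\subsection{The homogenization error}
Let $\zeta$ be uniformly distributed on $Q$ and independent of the medium, and put $\kappa_\ep(x):=\kappa(x/\ep+\zeta)$. The shift makes the field stationary under all of $\R^d$, and it may be omitted if $\kappa$ has this property already. Given $f\in L^2(\R^d)$, let $u_\ep,u^*\in H^1(\R^d)$ solve
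\begin{equation*}
u_\ep-\nabla\cdot(\kappa_\ep\nabla u_\ep)=f,\qquad u^*-\nabla\cdot(\kappa^*\nabla u^*)=f\quad\text{in }\R^d .
\end{equation*}
The error of the two-scale expansion is
\begin{equation*}
z_\ep:=u_\ep-u^*-\ep\sum_i\eta^{e_i}(\cdot/\ep+\zeta)\,\partial_iu^* .
\end{equation*}

\begin{theorem}\label{thm:pde}
Under the assumptions of Theorem \ref{thm:main}, for all $\ep>0$ and $f\in L^2(\R^d)$,
\begin{equation*}
\big(\EW\lVert u_\ep-u^*\rVert_{L^2}^2\big)^{1/2}+\big(\EW\lVert z_\ep\rVert_{H^1}^2\big)^{1/2}\leq9\,\ep\Lambda H\lVert f\rVert_{L^2}\leq c\,\ep\Lambda^4\log^5\Lambda\,\lVert f\rVert_{L^2}.
\end{equation*}
\end{theorem}

\begin{proof}
The computation is classical, cf.~\cite{JKO,GNO}, but we have to make sure that the sums over coordinates produce no factor of $d$. By density we may take $f$ in the Schwartz class. For $\xi\in\R^d$ let $j^\xi:=J^\xi-\kappa^*\xi$, and define the skew-symmetric \emph{flux corrector}
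\begin{equation*}
S^\xi_{lm}:=\Delta^{-1}(\partial_mj^\xi_l-\partial_lj^\xi_m).
\end{equation*}
Since $j^\xi$ is divergence-free, $\sum_m\partial_mS_{lm}^\xi=j_l^\xi$. By (\ref{eqn:etaH}), for all $k\in\R^d$,
\begin{equation}\label{eqn:kk}
\lVert\eta^k\rVert\leq\sqrt\Lambda\,H\lvert k\rvert,\qquad\lVert S^kk\rVert\leq2\lvert k\rvert\,\big\lVert\lvert D\rvert^{-1}j^k\big\rVert\leq2\Lambda H\lvert k\rvert^2 .
\end{equation}
Write $\eta_i$, $j_i$ and $S_i$ for $\eta^{e_i}$, $j^{e_i}$ and $S^{e_i}$ evaluated at $x/\ep+\zeta$, and sum over repeated indices. Skew-symmetry gives $\nabla\cdot(j_i\partial_iu^*)=-\ep\nabla\cdot(S_i\nabla\partial_iu^*)$, and hence
\begin{equation*}
z_\ep-\nabla\cdot(\kappa_\ep\nabla z_\ep)=-\ep\eta_i\partial_iu^*+\ep\nabla\cdot\big((\eta_i\kappa_\ep-S_i)\nabla\partial_iu^*\big).
\end{equation*}
Testing with $z_\ep$, we obtain
\begin{equation}\label{eqn:z}
\lVert z_\ep\rVert_{H^1}\leq\ep\big(\lVert\eta_i\partial_iu^*\rVert_{L^2}+\sqrt\Lambda\,\lVert\eta_i\nabla\partial_iu^*\rVert_{L^2}+\lVert S_i\nabla\partial_iu^*\rVert_{L^2}\big).
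\end{equation}
The mixed second moments of the fields $\eta_i$ and $S_i$ do not depend on $x$. By Plancherel's theorem, the mean squares of the three norms on the right-hand side of (\ref{eqn:z}) are therefore the integrals of
\begin{equation*}
\lVert\eta^k\rVert^2,\qquad\lvert k\rvert^2\lVert\eta^k\rVert^2,\qquad\lVert S^kk\rVert^2
\end{equation*}
against $\lvert\widehat{u^*}(k)\rvert^2\dd k$, where the Fourier transform is unitary. As $\kappa^*\geq I$, we have $\lvert\widehat{u^*}\rvert\leq\lvert\hat f\rvert/(1+\lvert k\rvert^2)$. By (\ref{eqn:kk}), the root mean square of (\ref{eqn:z}) is at most $4\ep\Lambda H\lVert f\rVert_{L^2}$. Adding the term $\ep\eta_i\partial_iu^*$ gives the bound $5\ep\Lambda H\lVert f\rVert_{L^2}$ for $u_\ep-u^*$.
\end{proof}

\subsection{Monte Carlo approximation of the effective conductivity}
Let $X$ be the diffusion associated with the Dirichlet form $\int\kappa\nabla v\cdot\nabla w\dd x$ on $L^2(\R^d)$. We take $X_0$ uniformly distributed on $Q$ and independent of the medium; for an $\R^d$-stationary medium one may equally well start at the origin. Set $Z_t:=\xi\cdot(X_t-X_0)$.

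\begin{theorem}\label{thm:msd}
Under the assumptions of Theorem \ref{thm:main}, for every unit vector $\xi$ and all $t>0$,
\begin{equation*}
0\leq\frac{\EW Z_t^2}{2t}-\xi\cdot\kappa^*\xi\leq\frac{\lVert\eta\rVert^2}{t}\leq\frac{c\Lambda^7\log^{10}\Lambda}{t}.
\end{equation*}
Under \textup{(A3)} the last bound may be replaced by $c\Lambda^{1+5/(d-2)}/t$. Moreover, $t$ times the bias converges to $\lVert\eta\rVert^2$ as $t\rightarrow\infty$.
\end{theorem}

\begin{proof}
We recall the time reversal argument of \cite{DeMasi}, see also \cite[proof of Theorem 7.2]{PS}. For $v\in H^1_{\mathrm{loc}}(\R^d)$ let $M^v$ be the martingale part of $v(X)$, and let $r_t$ denote time reversal on $[0,t]$. The Lyons-Zheng decomposition \cite[Section 5.7]{FOT} states that
\begin{equation}\label{eqn:LZ}
v(X_t)-v(X_0)=\tfrac12M_t^v-\tfrac12M_t^v\circ r_t .
\end{equation}
By symmetry of $X$ and stationarity of the medium, $r_t$ preserves the annealed law of every functional which is invariant under joint $\Z^d$-translations of path and medium.

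The function $x\mapsto\xi\cdot x+\eta(x)$ solves the conductivity equation. Hence
\begin{equation*}
M_t:=Z_t+R_t,\qquad R_t:=\eta(X_t)-\eta(X_0),
\end{equation*}
is a martingale, and $\EW M_t^2=2t\left<E,\kappa E\right>=2t\,\xi\cdot\kappa^*\xi$. Since $M_t\circ r_t=-M_t$, formula (\ref{eqn:LZ}) with $v=\eta$ gives
\begin{equation*}
\EW M_tR_t=\EW M_tM_t^\eta=2t\left<\kappa E,\chi\right>=0 .
\end{equation*}
Therefore
\begin{equation*}
\EW Z_t^2-2t\,\xi\cdot\kappa^*\xi=\EW R_t^2=2\lVert\eta\rVert^2-2\left<\eta,P_t\eta\right>,
\end{equation*}
where $P_t$ is the transition semigroup acting on $\HH$. It consists of non-negative self-adjoint contractions. As $t\rightarrow\infty$, it converges strongly to the projection onto the fields with vanishing gradient, which are the constants. Since $\eta$ has mean zero, all assertions follow from Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
Let $A$ be the average of $Z_t^2/(2t)$ over $n$ independent samples of the medium and the path, and let $\delta>0$. If
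\begin{equation*}
t\geq c\,\delta^{-1}\Lambda^7\log^{10}\Lambda\qquad\text{and}\qquad n\geq12\,\delta^{-2}\Lambda^2,
\end{equation*}
then $\EW(A-\xi\cdot\kappa^*\xi)^2\leq\delta^2$ in every dimension $d\geq3$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:msd} the bias is at most $\delta/2$. For $v(x)=\xi\cdot x$ the quadratic variation of $M^v$ grows at rate at most $2\Lambda$. So (\ref{eqn:LZ}) and It\^o's formula give
\begin{equation*}
\EW Z_t^4\leq\EW(M_t^v)^4\leq3(2\Lambda t)^2 .
\end{equation*}
Hence the variance of $A$ is at most $3\Lambda^2/n\leq\delta^2/4$.
\end{proof}

\begin{remark}
The corollary bounds the number and the duration of the paths. The cost of discretizing a path depends on how the medium is represented and is a separate matter.
\end{remark}

\section{Conclusion}\label{sec:concl}
For random conductivities with a finite range of dependence in dimension $d\geq3$, we have bounded the corrector, the homogenization error and the bias of the mean-square displacement by explicit powers of the contrast times absolute constants, with the optimal rates $\ep$ and $1/t$. In particular, neither the number nor the duration of the paths in the Monte Carlo method of \cite{PS} has to grow with the dimension.

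Our powers of $\Lambda$ are sharp in high dimensions, but we do not expect them to be sharp for small $d$. We do not know whether $\lVert\eta\rVert^2\leq c\Lambda$ holds for all $d\geq3$. The argument does not apply in the plane, where Hardy's inequality fails and a stationary corrector does not exist in general. Nor does it apply to systems, because Lemma \ref{lem:cacc} uses the scalar structure of the equation. Boundary layers, which have to be taken into account for electrode models on bounded domains, are not treated here.

\end{document}
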